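\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand\bC{\mathbb C}
\newcommand\bO{\mathbb O}
\newcommand\bfG{\mathbf G}
\newcommand\bfS{\mathbf S}
\newcommand\bfY{\mathbf Y}
\newcommand\CO{\mathcal O}
\newcommand\CL{\mathcal L}
\newcommand\fg{\mathfrak g}
\newcommand\fc{\mathfrak c}
\newcommand\fm{\mathfrak m}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\ad{\operatorname{ad}}
\newcommand\vol{\operatorname{vol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Rigid Wavefront Sets: a Finiteness Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

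\begin{abstract}
The orbit method suggests that a rigid nilpotent orbit should carry only finitely many irreducible representations for each orbit datum. We prove this for all semisimple $p$-adic groups and their finite central extensions, with no restriction on $p$ and no unitarity assumption. If a rigid orbit is maximal in the local character expansion of $\pi$, then its coefficient is at least a constant times $q^{\mathrm{depth}(\pi)}$, and only finitely many irreducible $\pi$ have this coefficient below a given bound. If the reductive centralizer of the orbit has no anisotropic factor, then the orbit is maximal for only finitely many irreducible representations altogether. For special orbits of split groups and large $p$, we show that finiteness characterizes rigidity.
\end{abstract}

\maketitle

\section{\bf Introduction: a finiteness problem}

Let $F$ be a finite extension of $\mathbb Q_p$, with ring of integers $\mathfrak o$, uniformizer $\varpi$ and residue field of order $q$. Let $\bfG\neq1$ be a connected semisimple $F$-group and $\fg$ the Lie algebra of $\bfG(F)$. The group $G$ is either $\bfG(F)$ or a topological central extension of $\bfG(F)$ by a finite group. Representations are smooth and complex. We identify $\fg$ with $\fg^*$ by the Killing form $\langle\ ,\ \rangle$, and we fix an isomorphism $\bar F\cong\bC$.

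\subsection{Leading orbits} Let $\pi$ be a representation of $G$ of finite length. In a neighborhood of $0\in\fg$, its character has an expansion
\begin{equation}\label{e:LCE}
\Theta_\pi\circ\exp=\sum_{\CO}c_\CO(\pi)\,\widehat\mu_\CO,
\end{equation}
where $\CO$ runs over the nilpotent $G$-orbits in $\fg$ and $\mu_\CO$ is a fixed positive invariant measure on $\CO$. This is due to Howe \cite{Ho} and Harish-Chandra \cite{HC}, and to W.-W.~Li \cite{LiW} for central extensions.

We call $\CO$ a \emph{leading orbit} of $\pi$ if it is maximal, for the $p$-adic closure order, among the orbits with nonzero coefficient in (\ref{e:LCE}). The leading orbits form the wavefront set of $\pi$. With a suitable normalization of $\mu_\CO$, a leading coefficient $c_\CO(\pi)$ is the dimension of the generalized Whittaker quotient of $\pi$ along $\CO$, see \cite{MW,Va,Pa}. Set
\[
\Pi(\CO)=\{\pi\text{ irreducible}:\CO\text{ is a leading orbit of }\pi\},\qquad
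\Pi(\CO,N)=\{\pi\in\Pi(\CO):c_\CO(\pi)\le N\},
\]
where representations are taken up to isomorphism.

Fix a sufficiently small $\mathfrak o$-lattice $\CL\subset\fg$, as in section \ref{s:K}, and put $K_n=\exp(\varpi^n\CL)$. The \emph{level} of $\pi\ne0$ is
\[
\ell(\pi)=\min\{n\ge0:\pi^{K_n}\neq0\}.
\]
For irreducible representations of $\bfG(F)$, the level and the Moy--Prasad depth differ by a bounded amount.

\subsection{Rigid orbits} A nilpotent orbit in $\fg_\bC$ is \emph{rigid} if it is not induced, in the sense of Lusztig and Spaltenstein, from a proper Levi subalgebra. We call $\CO$ rigid if its geometric orbit is rigid. Choose an $\mathfrak{sl}_2$-triple $(e,h,f)$ in $\fg$ with $e\in\CO$, and let $\fc$ be its centralizer in $\fg$. If $\CO$ is rigid, then $\fc$ is semisimple.

In the orbit method, the representations attached to rigid orbits are the building blocks that no induction produces. One expects finitely many of them for each \emph{orbit datum}, that is, for each orbit together with a finite-dimensional representation of a cover of its reductive centralizer. We refer to \cite{Vo} for real groups and to \cite{Ne} for $p$-adic groups. The generalized Whittaker quotient along a leading orbit is such a datum, so we put the expectation in the following form.

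\begin{problem}\label{pb}
Suppose $\CO$ is rigid. Is $\Pi(\CO,N)$ finite for every $N$? Is $\Pi(\CO)$ itself finite when $\fc$ has no anisotropic simple factor?
\end{problem}

For enveloping algebras, there is a theorem of this kind due to Premet \cite{Pr1}: the finite $W$-algebra of a rigid orbit has only finitely many one-dimensional representations. For $p$-adic groups, the earlier results that we know of concern small orbits and come from classifications. They include the uniqueness theorems for minimal representations \cite{GS,LoSa} and the classification of the unitary representations of low rank of classical groups \cite{LiJ}. The difficulty in general is that there is no $p$-adic infinitesimal character on which a $W$-algebra could impose equations. A priori, $\Pi(\CO)$ can meet infinitely many Bernstein components.

We answer both questions affirmatively.

\begin{theorem}[Rigid orbits]\label{t:main}
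Let $\CO$ be a rigid nilpotent orbit in $\fg$.
\begin{enumerate}
\item There is a constant $C$ such that $q^{\ell(\pi)}\le C\,c_\CO(\pi)$ for all $\pi\in\Pi(\CO)$.
\item The set $\Pi(\CO,N)$ is finite for every $N$.
\item If no simple factor of $\fc$ is anisotropic over $F$, then $\Pi(\CO)$ is finite.
\end{enumerate}
\end{theorem}

By (2), an irreducible representation with a rigid leading orbit is determined up to finitely many possibilities by its generalized Whittaker quotient along that orbit. The hypothesis in (3) is automatic when $\fc_\bC$ has no factor of type $A$. If $\bfG$ is split, it holds for at least one rational form of every rigid orbit.

\begin{remark}\label{r:sharp} Neither (1) nor (3) can be improved in general.
\begin{enumerate}
\item[(a)] Let $G$ be the norm one group of the quaternion division algebra and $\CO=0$. There are irreducible representations of arbitrarily large level $\ell$, and their dimensions are $O(q^\ell)$. So the exponent in (1) is attained.
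\item[(b)] The orbit $(2^4,1^{2n-8})$ of $Sp(2n)$, $n\ge5$, is rigid. Consider the rational form attached to the anisotropic quadratic space $V$ of dimension $4$. It is the leading orbit of the theta lift of each of the infinitely many irreducible representations of the compact group $O(V)$, see \cite{MW,GZ}.
\end{enumerate}
\end{remark}

\subsection{Slodowy slices} Theorem \ref{t:main} follows from a statement about arbitrary nilpotent orbits. Let $S=e+\fg^f$ be the $F$-points of the Slodowy slice. For $X\in S$, we call $G\cdot X\cap S$ the \emph{leaf} of $X$.

\begin{definition}
Put
\[
\kappa(\CO)=\min\left\{\tfrac12(\dim G\cdot X-\dim\CO): X\in S\setminus\{e\}\text{ and the leaf of $X$ is bounded}\right\},
\]
with $\kappa(\CO)=\infty$ if there is no such $X$. This is a nonnegative integer or $\infty$, and it does not depend on the triple.
\end{definition}

\begin{theorem}\label{t:general}
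Let $\CO$ be any nilpotent orbit in $\fg$.
\begin{enumerate}
\item Consider the representations $\pi$ of finite length having $\CO$ as a leading orbit. If $\kappa(\CO)<\infty$, there is $\varepsilon>0$ such that all of them satisfy
\[
c_\CO(\pi)\ge\varepsilon\,q^{\kappa(\CO)\ell(\pi)}.
\]
If $\kappa(\CO)=\infty$, their levels are bounded.
\item If $\kappa(\CO)>0$, then $\Pi(\CO,N)$ is finite for every $N$. If $\kappa(\CO)=\infty$, then $\Pi(\CO)$ is finite.
\end{enumerate}
\end{theorem}

In section \ref{s:leaves}, we will show that $\kappa(\CO)\ge1$ for rigid orbits, and that $\kappa(\CO)=\infty$ under the hypothesis of Theorem \ref{t:main}(3).

In section \ref{s:level}, we will prove Theorem \ref{t:general}(1). The Fourier transform of the character descends to a distribution on $S$. We show that it gives a nonnegative mass to each large shell around $e$, and that these masses add up to $c_\CO(\pi)$, up to a fixed factor. If the level is large, then the outermost shell of positive mass is far out. After rescaling, it produces a bounded leaf, and the dimension of this leaf bounds the mass from below. Section \ref{s:induction} passes from bounded level to finiteness.

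The tools are classical: Harish-Chandra's descent to a transversal slice \cite{HC}, and the characters of small compact open subgroups used in \cite{Ho,MW}. Deng \cite{De} has recently combined rational Slodowy slices with these characters to decide which generalized Whittaker models are nonzero. For large $p$, the relation between wavefront sets of positive depth and asymptotic cones is studied in \cite{CO,Ts}.

Finally, in section \ref{s:special} we will prove a converse.

\begin{theorem}[Special orbits of split groups]\label{t:converse}
Suppose $\bfG$ is split, $G=\bfG(F)$, and $p$ is large enough for Theorem \ref{t:CMBO} to apply to the Levi subgroups of $\bfG$. A special nilpotent orbit $\bO\subset\fg_\bC$ is rigid if and only if $\Pi(\CO,N)$ is finite for every $N$ and every rational orbit $\CO\subset\bO$.
\end{theorem}

\begin{remark}
We do not classify the members of these finite sets or prove that they are unitary. The constants depend on $G$ and are not made explicit.
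\end{remark}

\section{\bf Bounded leaves}\label{s:leaves}

Write $d=\dim\CO$, let $\bO$ be the geometric orbit of $e$, and let $\bfS=e+\fg^f_\bC$. Let $\lambda$ be the cocharacter of $\bfG$ defined by $h$, and set
\[
\gamma_t(X)=t^2\Ad(\lambda(t))^{-1}X,\qquad t\in\bC^\times.
\]
This action preserves $\bfS$ and fixes $e$. It acts by $t^{i+2}$ on the $(-i)$-eigenspace of $\ad h$ in $\fg^f_\bC$, $i\ge0$, so it contracts $\bfS$ to $e$. We will use the following facts.

\begin{itemize}
\item[(S1)] For $X\in\bfS$, we have $[\fg_\bC,X]+\fg^f_\bC=\fg_\bC$. In particular $\dim\bfG\cdot X\ge d$, and the scheme $\bfG\cdot X\cap\bfS$ is smooth of pure dimension $\dim\bfG\cdot X-d$. Moreover $\bO\cap\bfS=\{e\}$. See \cite[\S2]{GG}.
\item[(S2)] The variety $\bfS$ carries the transverse Poisson structure \cite[\S3]{GG}. Its symplectic leaves are the connected components of the varieties $\bfG\cdot X\cap\bfS$. If $\fm\subset\bC[\bfS]$ is the maximal ideal of $e$, then the bracket induced on $\fm/\fm^2=(\fg_\bC^f)^*=\fg^e_\bC$ is the Lie bracket of $\fg^e_\bC$.
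\item[(S3)] If $\bO$ is rigid, then $\bO$ is the only sheet of $\fg_\bC$ containing $e$ \cite{Bo}. Recall that the sheets are the irreducible components of the loci of constant orbit dimension.
\item[(S4)] If $\fg_\bC$ is simple and $\bO$ is rigid, then $\fg_\bC^e=[\fg_\bC^e,\fg_\bC^e]+\bC e$. This is due to Yakimova \cite{Ya} for classical types and to de Graaf \cite{dG} for exceptional types, see \cite[\S2.4]{Pr2}.
\end{itemize}
Since $\fg^e$ is the semidirect product of $\fc$ and a nilpotent ideal containing $e$, (S4) implies that $\fc$ is semisimple for rigid orbits.

The second part of the next proposition is a Poisson version of the argument by which one-dimensional representations of $W$-algebras are counted in \cite[Proposition 11]{PT} and \cite[\S2.4]{Pr2}.

\begin{proposition}\label{p:kappa}
Suppose $\CO$ is rigid. Then
\begin{enumerate}
\item $\dim\bfG\cdot X>d$ for every $X\in\bfS\setminus\{e\}$, so $\kappa(\CO)\ge1$;
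\item if no simple factor of $\fc$ is anisotropic, then $\kappa(\CO)=\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Suppose $\dim\bfG\cdot X=d$. The set $\{\gamma_tX\}\cup\{e\}$ is irreducible and consists of elements with orbit dimension $d$, so it lies in a sheet containing $e$. By (S3) and (S1), $X\in\bO\cap\bfS=\{e\}$.

(2) Let $X\in S$ have a bounded leaf. If $u\in\fc$ is nilpotent and $Y$ is in the leaf, then $t\mapsto\exp(t\ad u)Y$, $t\in F$, is a polynomial map with values in the leaf. It is bounded, hence constant, so $[u,Y]=0$. The span of the nilpotent elements of $\fc$ is an ideal, and by hypothesis it meets every simple factor nontrivially. Therefore $\fc$ centralizes the leaf.

Let $\bfY$ be the symplectic leaf of $\bfS$ through $X$. Since $G\cdot X$ is open in the $F$-points of $\bfG\cdot X$, the leaf of $X$ contains a $p$-adic neighborhood of $X$ in $\bfY(F)$. Such a neighborhood is Zariski dense in the smooth connected variety $\bfY$. Thus $\fc_\bC$ centralizes $\bfY$.

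We claim that $\dim\bfY=0$. By (S1) and (1), this gives $X=e$, as required. The slice, the symplectic leaf and $\fc_\bC$ decompose along the simple ideals of $\fg_\bC$, so we may assume that $\fg_\bC$ is simple.

Let $I\subset\fm$ be the ideal of the Zariski closure $Z$ of $\bigcup_t\gamma_t\bfY$. It is a Poisson ideal, because each $\gamma_t\bfY$ is a symplectic leaf. By (S2), the image $\mathfrak i$ of $I$ in $\fm/\fm^2=\fg_\bC^e$ is a Lie ideal. For $u,v\in\fc_\bC$, the function
\[
Y\mapsto\langle[u,v],Y\rangle=\langle u,[v,Y]\rangle
\]
vanishes on $Z$, and its class in $\fm/\fm^2$ is $[u,v]$. Hence $\mathfrak i\supset[\fc_\bC,\fc_\bC]=\fc_\bC$, and the Lie algebra $\fg^e_\bC/\mathfrak i$ is nilpotent. By (S4), its abelianization has dimension at most one, so it has dimension at most one itself. But $\fg^e_\bC/\mathfrak i=\fm/(I+\fm^2)$ is the cotangent space at $e$ of the irreducible variety $Z$. It follows that $\dim\bfY\le\dim Z\le1$. Since $\bfY$ is symplectic, $\dim\bfY=0$.
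\end{proof}

\section{\bf The bound for the level}\label{s:level}

In this section $\CO$ is arbitrary and $\pi$ has finite length. No constant depends on $\pi$.

\subsection{Characters of compact open subgroups}\label{s:K}
There is an open and closed $G$-stable neighborhood $D$ of $0$ in $\fg$ on which $\exp:D\to G$ is defined and $G$-equivariant. For $\bfG(F)$, see \cite{HC}. For an extension with kernel of order $m$, one shrinks $D$ and defines $\exp X$ as the $m$-th power of any lift of $\exp(X/m)$.

Fix a nontrivial character $\psi$ of $F$, and write $\widehat\varphi(\xi)=\int_\fg\varphi(Y)\psi(\langle\xi,Y\rangle)\,dY$. Define a $G$-invariant distribution $\mu_\pi$ on $\fg$ by
\[
\mu_\pi(\widehat\varphi)=\operatorname{tr}\int_D\varphi(Y)\,\pi(\exp Y)\,dY,\qquad\varphi\in C_c^\infty(\fg).
\]
Then (\ref{e:LCE}) says that $\mu_\pi(\widehat\varphi)=\sum c_{\CO'}(\pi)\mu_{\CO'}(\widehat\varphi)$ when $\varphi$ is supported close enough to $0$.

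Take the lattice $\CL\subset D$ so small that the Campbell--Hausdorff formula holds on it and $[\CL,\CL]\subset p^3\CL$. Then the $K_n$ are compact open subgroups, normal in $K_0$, and $\exp$ induces group isomorphisms $\varpi^n\CL/\varpi^{2n}\CL\cong K_n/K_{2n}$. The dual lattice
\[
\Lambda=\{X\in\fg:\psi(\langle X,\CL\rangle)=1\}
\]
is $K_0$-stable. Each $X\in\Lambda$ defines a character $\exp Y\mapsto\psi(\varpi^{-2n}\langle X,Y\rangle)$ of $K_n/K_{2n}$. Let $m_n(X)$ be its multiplicity in $\pi$. The function $m_n$ on $\Lambda/\varpi^n\Lambda$ takes nonnegative integer values and is $K_0$-invariant. It vanishes identically if $2n<\ell(\pi)$.

For $\phi\in C_c^\infty(\fg)$, set
\[
\mu_{\pi,n}(\phi)=\mu_\pi\big(\xi\mapsto\phi(\varpi^{2n}\xi)\big).
\]

\begin{lemma}\label{l:pos}
If $\phi$ is supported in $\Lambda$ and invariant under translation by $\varpi^n\Lambda$, then
\[
\mu_{\pi,n}(\phi)=\sum_{X\in\Lambda/\varpi^n\Lambda}m_n(X)\phi(X).
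\]
\end{lemma}

\begin{proof}
We may assume that $\phi$ is the characteristic function of $X+\varpi^n\Lambda$. Then $\phi(\varpi^{2n}\,\cdot\,)=\widehat\varphi$, where
\[
\varphi(Y)=\vol(\varpi^n\CL)^{-1}\psi(-\varpi^{-2n}\langle X,Y\rangle)\,1_{\varpi^n\CL}(Y).
\]
The operator $\int\varphi(Y)\pi(\exp Y)\,dY$ is the projection onto the eigenspace of $K_n$ for the character defined by $X$.
\end{proof}

\begin{lemma}\label{l:count}
Let $X\in\Lambda$ and $r=\dim G\cdot X$. There are a neighborhood $U$ of $X$ in $\Lambda$ and $\varepsilon>0$ such that, for all $Y\in U$ and $n\ge0$, the $K_0$-orbit of $Y$ in $\Lambda/\varpi^n\Lambda$ has at least $\varepsilon q^{nr}$ elements.
\end{lemma}

\begin{proof}
Use the norm on $\fg$ with unit ball $\Lambda$. Let $V$ be a complement to $\fg^X$, so that $\dim V=r$, and choose $\delta>0$ with $|[Z,X]|\ge\delta|Z|$ for $Z\in V$. The map $(Z,Y)\mapsto\Ad(\exp Z)Y$ is analytic. Hence there are a lattice $V_0\subset V\cap\CL$ and a neighborhood $U$ of $X$ such that
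\[
\big|\Ad(\exp Z)Y-\Ad(\exp Z')Y-[Z-Z',X]\big|<\delta|Z-Z'|
\]
for $Y\in U$ and distinct $Z,Z'\in V_0$. So $|\Ad(\exp Z)Y-\Ad(\exp Z')Y|\ge\delta|Z-Z'|$. The orbit therefore has at least as many elements as the quotient of $V_0$ by $\{Z\in V_0:|Z|\le\delta^{-1}q^{-n}\}$.
\end{proof}

\subsection{Descent to the slice}
Multiplying $e$ by a square, we may assume that $e\in\Lambda$. Put $\gamma=\gamma_\varpi$, and let $z\in G$ lie over $\lambda(\varpi)$. Thus $\gamma(X)=\varpi^2\Ad(z)^{-1}X$.

By (S1), the map $\Phi:G\times S\to\fg$, $\Phi(g,X)=\Ad(g)X$, is a submersion. Normalize the Haar measure on $G$ by $\vol(K_0)=1$, and fix a Haar measure on $S$. For $u\in C_c^\infty(G)$ and a compact open set $E\subset S$, the image under $\Phi$ of the measure $u(g)1_E(X)\,dg\,dX$ has a density $\phi_{u,E}\in C_c^\infty(\fg)$. Write $\phi_E=\phi_{1_{K_0},E}$. This function is nonnegative, and it is positive exactly on the compact open set $K_0\cdot E$.

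For a $G$-invariant distribution $T$ on $\fg$, put $T^S(E)=T(\phi_E)$. This is finitely additive in $E$.

\begin{lemma}\label{l:scale}
For all $n\ge0$, we have $T\big(\phi_E(\varpi^{2n}\,\cdot\,)\big)=q^{nd}\,T^S(\gamma^{-n}E)$.
\end{lemma}

\begin{proof}
The distribution $u\mapsto T(\phi_{u,E})$ on $G$ is left invariant, so $T(\phi_{u,E})=T^S(E)\int u$. Next, we have $\varpi^2\Phi(g,X)=\Phi(gz,\gamma X)$. Multiplication by $\varpi^2$ scales volumes in $\fg$ by $q^{-2\dim\fg}$. The map $\gamma$ scales volumes in $S$ by $q^{-k}$, where $k$ is the sum of the numbers $i+2$ over the eigenvalues $-i$ of $\ad h$ on $\fg^f$. Thus $k=\dim\fg+\dim\fg^f=2\dim\fg-d$. It follows that
\[
\phi_{u,E}(\varpi^2\,\cdot\,)=q^d\,\phi_{u(\,\cdot\,z),\gamma^{-1}E}.
\]
Since $G$ is unimodular, the lemma follows by iteration.
\end{proof}

Choose a lattice $\mathfrak b\subset\fg^f\cap\Lambda$ which is the sum of its intersections with the eigenspaces of $\ad h$. Set
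\[
B=e+\mathfrak b,\qquad A=B\setminus\gamma B.
\]
These are compact open subsets of $S$ contained in $\Lambda$. We have $\gamma B\subset B$ and $e\notin A$, and $S\setminus B$ is the disjoint union of the shells $\gamma^{-k}A$, $k\ge1$. Define
\[
b_n(\pi)=q^{-nd}\mu_{\pi,n}(\phi_B),\qquad a_n(\pi)=q^{-nd}\mu_{\pi,n}(\phi_A).
\]
Fix $n_0\ge1$ such that $\phi_A$ and $\phi_B$ are invariant under translation by $\varpi^{n_0}\Lambda$.

\begin{proposition}\label{p:mass}
Suppose $\CO$ is a leading orbit of $\pi$, and put $\beta=\mu_\CO(\phi_B)>0$.
\begin{enumerate}
\item For $n\ge n_0$, we have $b_n(\pi)\ge0$ and $b_n(\pi)-b_{n-1}(\pi)=a_n(\pi)\ge0$.
\item For all large $n$, depending on $\pi$, we have $b_n(\pi)=\beta\,c_\CO(\pi)$.
\item We have $c_\CO(\pi)\ge\varepsilon_0$, for a constant $\varepsilon_0>0$.
\item If $\ell(\pi)>2n_0$, then there is a largest integer $n=n(\pi)$ with $a_n(\pi)\neq0$. It satisfies
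\[
2n\ge\ell(\pi)\qquad\text{and}\qquad 0<a_n(\pi)\le\beta\,c_\CO(\pi).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By Lemma \ref{l:scale}, $b_n=\mu_\pi^S(\gamma^{-n}B)$ and $a_n=\mu_\pi^S(\gamma^{-n}A)$. This gives the identity. The inequalities follow from Lemma \ref{l:pos}.

(2) The function $\phi_B(\varpi^{2n}\,\cdot\,)$ is the Fourier transform of a function whose support shrinks to $0$ as $n\to\infty$. By (\ref{e:LCE}) and Lemma \ref{l:scale}, for large $n$ we have
\[
b_n=\sum_{\CO'}c_{\CO'}(\pi)\,\mu_{\CO'}^S(\gamma^{-n}B).
\]
Nilpotent orbits are stable under multiplication by squares, hence under $\gamma$. So if $\CO'$ meets $S$, then $e$ lies in its closure. Since $\CO$ is leading, only $\CO'=\CO$ contributes. Finally, $\CO\cap S=\{e\}$ gives $\mu_\CO^S(\gamma^{-n}B)=\mu_\CO^S(B)=\beta$.

(3) For large $n$, we have $b_n\ne0$ by (2). By Lemma \ref{l:pos} and the $K_0$-invariance of $m_n$, there is $Y\in B$ with $m_n(Y)\ge1$. By (S1), Lemma \ref{l:count} and the compactness of $B$, the $K_0$-orbit of $Y$ in $\Lambda/\varpi^n\Lambda$ has at least $\varepsilon q^{nd}$ elements, with $\varepsilon$ independent of $Y$ and $n$. Hence $\beta c_\CO(\pi)=b_n\ge\varepsilon\min_{K_0\cdot B}\phi_B$.

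(4) Let $n_1=\lfloor(\ell(\pi)-1)/2\rfloor\ge n_0$. Since $m_{n_1}=0$, we have $b_{n_1}=0$. By (2), the sequence $b_n$ is eventually equal to a nonzero constant. So $n(\pi)$ exists and $n(\pi)\ge n_1+1\ge\ell(\pi)/2$. For $n=n(\pi)$, (1) gives $0<a_n\le b_n=\beta c_\CO(\pi)$.
\end{proof}

\subsection{The outermost shell}

\begin{proposition}\label{p:limit}
Let $\pi_j$ be representations of finite length with leading orbit $\CO$, such that $\ell(\pi_j)\to\infty$. Then there are an element $X\in S\setminus\{e\}$ with bounded leaf and $\varepsilon>0$ such that, along a subsequence,
\[
c_\CO(\pi_j)\ge\varepsilon\,q^{\frac12(\dim G\cdot X-d)\,\ell(\pi_j)}.
\]
\end{proposition}

\begin{proof}
Put $n_j=n(\pi_j)$, so that $n_j\to\infty$, and write $m^j_n$ for the multiplicity functions of $\pi_j$. Since $a_{n_j}(\pi_j)>0$, Lemma \ref{l:pos} and $K_0$-invariance give $X_j\in A$ with $m^j_{n_j}(X_j)\ge1$. Passing to a subsequence, we may assume that $X_j$ converges to some $X\in A$. In particular $X\ne e$. Let $r=\dim G\cdot X\ge d$.

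By Proposition \ref{p:mass}(4) and Lemmas \ref{l:pos} and \ref{l:count}, for large $j$ we have
\[
\beta\,c_\CO(\pi_j)\ge a_{n_j}(\pi_j)\ge q^{-n_jd}\cdot\varepsilon q^{n_jr}\cdot\min_{K_0\cdot A}\phi_A.
\]
As $2n_j\ge\ell(\pi_j)$, this is the required inequality.

It remains to show that the leaf of $X$ is bounded. We claim that it is contained in $B$. Otherwise $\Ad(g)X\in\gamma^{-k}A$ for some $g\in G$ and $k\ge1$. With $g'=z^{-k}g$, this says that $\varpi^{2k}\Ad(g')X\in A$. The set $K_0\cdot A$ is open in $\fg$, so there is a compact open neighborhood $U\subset\Lambda$ of $X$ with
\[
U':=\varpi^{2k}\Ad(g')U\subset K_0\cdot A.
\]
The $G$-invariance of $\mu_{\pi_j}$ gives
\begin{equation}\label{e:move}
\mu_{\pi_j,n_j+k}(1_{U'})=\mu_{\pi_j,n_j}(1_U).
\end{equation}
The sets $U$ and $U'$ do not depend on $j$. So for large $j$, both are unions of cosets of $\varpi^{n_j}\Lambda$, and $X_j\in U$. By Lemma \ref{l:pos}, the right hand side of (\ref{e:move}) is then at least $1$. Hence $m^j_{n_j+k}$ is nonzero at some point of $U'\subset K_0\cdot A$. By Lemma \ref{l:pos} again, $a_{n_j+k}(\pi_j)>0$. This contradicts the maximality of $n_j$.
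\end{proof}

\begin{proof}[Proof of Theorem \ref{t:general}(1)]
If $\kappa(\CO)=\infty$, Proposition \ref{p:limit} shows that the levels are bounded. Suppose $\kappa(\CO)<\infty$ and $c_\CO(\pi_j)q^{-\kappa(\CO)\ell(\pi_j)}\to0$ for some sequence $\pi_j$. By Proposition \ref{p:mass}(3), $\ell(\pi_j)\to\infty$. This contradicts Proposition \ref{p:limit}, since the element $X$ there satisfies $\frac12(\dim G\cdot X-d)\ge\kappa(\CO)$.
\end{proof}

\section{\bf Parabolic induction}\label{s:induction}

Parabolic and Levi subgroups of $G$ are the preimages of those of $\bfG(F)$. We write $i_P$ and $r_P$ for normalized induction and Jacquet restriction. For a Levi subgroup $M$, let $\mathcal P(M)$ be the set of parabolic subgroups with Levi factor $M$, let $W(M)=N_G(M)/M$, and let $\Psi(M)$ be the complex torus of unramified characters of $M$.

We need the following standard results, see \cite{Be,Re}, and \cite{KS,FP} for central extensions. Here $\sigma$ is an irreducible supercuspidal representation of $M$.

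\begin{itemize}
\item[(B1)] The irreducible representations with a nonzero $K_n$-fixed vector lie in finitely many Bernstein components.
\item[(B2)] For $P,P'\in\mathcal P(M)$, the composition factors of $r_{P'}i_P\sigma$ are the $w\sigma$, $w\in W(M)$. The composition factors of $i_P\sigma$ do not depend on $P$. An irreducible $\pi$ is one of them if and only if $\sigma$ occurs in $r_P\pi$ for some $P\in\mathcal P(M)$, and for any such $P$ it embeds in $i_P\sigma$.
\item[(B3)] The functor $i_Q$ is left adjoint to $r_{\bar Q}$, where $\bar Q$ is opposite to $Q$.
\item[(B4)] The representation $i_P(\sigma\otimes\chi)$ is irreducible for $\chi$ in a nonempty Zariski open subset of $\Psi(M)$. The stabilizer of $\sigma$ in $\Psi(M)$ is finite.
\end{itemize}

\subsection{Representations that are not induced}
The next statement is a variant of the finiteness of discrete representations in \cite{BDK}. It is probably known, and we include a proof that also applies to central extensions.

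\begin{proposition}\label{p:induced}
All but finitely many irreducible representations of level at most $n$ are isomorphic to $i_Q\tau$, with $Q$ a proper parabolic subgroup and $\tau$ irreducible.
\end{proposition}

\begin{proof}
By (B1), it is enough to treat the cuspidal supports $(M,\sigma)$ with $\sigma=\sigma_0\otimes\chi$, for a fixed pair $(M,\sigma_0)$ and $\chi\in\Psi(M)$. Let $\mathbf A_M$ be the split center of $M$. For a reduced root $\alpha$ of $\mathbf A_M$, let $M_\alpha\supset M$ be the corresponding Levi subgroup. Let $W_\chi\subset W(M)$ be the stabilizer of $\sigma$, and let $R_\chi$ be the set of $\alpha$ for which the representation of $M_\alpha$ induced from $\sigma$ is reducible. Let $\mathbf A_\chi$ be the largest subtorus of $\mathbf A_M$ which is fixed pointwise by $W_\chi$ and killed by $R_\chi$.

\smallskip
\noindent{\bf Step 1.} \emph{Only finitely many $\chi$ have $\mathbf A_\chi=1$.}

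Let $w\in W(M)$. If $w$ lies in both $W_\chi$ and $W_{\chi\eta}$, then $w(\eta)\eta^{-1}$ lies in the finite stabilizer of $\sigma_0$. So $\{\chi:w\in W_\chi\}$ is contained in finitely many cosets of $\Psi(M)^w$.

The set $\{\chi:\alpha\in R_\chi\}$ is not Zariski dense, by (B4). It is stable under the image $\Psi_\alpha$ of $\Psi(M_\alpha)$, which is a subtorus of codimension one. So it is contained in finitely many cosets of $\Psi_\alpha$.

Therefore the $\chi$ with a given value $(W',R')$ of $(W_\chi,R_\chi)$ lie in finitely many cosets of
\[
\Psi(M)^{W'}\cap\bigcap_{\alpha\in R'}\Psi_\alpha.
\]
A $W(M)$-invariant inner product identifies the Lie algebra of this group with $X_*(\mathbf A_\chi)\otimes\bC$. Hence the group is finite if $\mathbf A_\chi=1$. There are finitely many pairs $(W',R')$, and Step 1 follows.

Each $\chi$ accounts for finitely many irreducible representations. From now on, let $\pi$ be irreducible with cuspidal support $(M,\sigma)$, and suppose $\mathbf A_\chi\ne1$. The centralizer $L$ of $\mathbf A_\chi$ is a proper Levi subgroup. It contains $M_\alpha$ for all $\alpha\in R_\chi$, and $W_\chi\subset N_L(M)/M$. Choose $Q\in\mathcal P(L)$, and choose $P\in\mathcal P(M)$ such that $\sigma$ occurs in $r_P\pi$. Put
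\[
P_1=(P\cap L)N_Q,\qquad P_2=(P\cap L)N_{\bar Q},
\]
where $N_Q$ and $N_{\bar Q}$ are the unipotent radicals.

\smallskip
\noindent{\bf Step 2.} \emph{The representation $\sigma$ occurs in $r_{P_1}\pi$ and in $r_{P_2}\pi$.}

Suppose $P',P''\in\mathcal P(M)$ are adjacent along a root $\alpha\notin R_\chi$, and $\sigma$ occurs in $r_{P'}\pi$. Both groups lie in one parabolic subgroup $R$ with Levi factor $M_\alpha$. Then $r_R\pi$ has a composition factor with cuspidal support $(M,\sigma)$. By (B2) and the irreducibility of the induced representation, this factor is $i_{P''\cap M_\alpha}\sigma$. So $\sigma$ occurs in $r_{P''}\pi$. A minimal gallery from $P$ to $P_1$ or $P_2$ crosses only walls of roots outside $L$, and these roots are not in $R_\chi$. Step 2 follows.

\smallskip
\noindent{\bf Step 3.} \emph{The representation $\pi$ is induced from $Q$.}

Let $J$ be the representation of $L$ induced from $\sigma$ via $P\cap L$. By Step 2 and (B2), $\pi$ embeds in $i_QJ$. Hence it embeds in $i_Q\tau$ for some composition factor $\tau$ of $J$. For a representation $V$ of $L$ of finite length, let $t(V)$ be the number of its composition factors with cuspidal support $(M,\sigma)$. Step 2 gives $t(r_{\bar Q}\pi)\ge1$.

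We claim that $t(r_{\bar Q}i_Q\tau)=1$. By (B3), every composition factor $\tau'$ of $J$ embeds in $r_{\bar Q}i_Q\tau'$. So, in the Grothendieck group,
\[
E=r_{\bar Q}i_QJ-J=\sum_{\tau'}(r_{\bar Q}i_Q\tau'-\tau')
\]
is a sum of classes of actual representations. Let $P'$ be any parabolic subgroup of $L$ with Levi factor $M$. By (B2) and the inclusion $W_\chi\subset N_L(M)/M$, the multiplicity of $\sigma$ is $|W_\chi|$ both in $r_{P'}r_{\bar Q}i_QJ$ and in $r_{P'}J$. Hence $t(E)=0$, which proves the claim.

By exactness, $t(r_{\bar Q}(i_Q\tau/\pi))=0$. Then (B3) gives
\[
\operatorname{Hom}_G(i_Q\tau,\,i_Q\tau/\pi)=\operatorname{Hom}_L(\tau,\,r_{\bar Q}(i_Q\tau/\pi))=0,
\]
and therefore $\pi=i_Q\tau$.
\end{proof}

\subsection{Twisting by characters}

\begin{proposition}\label{p:twist}
Let $Q$ be a proper parabolic subgroup with Levi factor $L$, and let $\tau$ be an irreducible representation of $L$. Suppose $\CO$ is a leading orbit of $i_Q\tau$, and put $N=c_\CO(i_Q\tau)$. Then the levels of the members of $\Pi(\CO,N)$ are unbounded, and $\kappa(\CO)=0$.
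\end{proposition}

\begin{proof}
Choose an $F$-rational character $\delta$ of $L$ that is nontrivial on its split center. For a smooth character $\eta$ of $F^\times$, put $\pi_\eta=i_Q(\tau\otimes\eta\circ\delta)$. Let $g_1,\dots,g_s$ represent $Q\backslash G/K_0$. Since $K_n$ is normal in $K_0$, Mackey's formula shows that $\pi_\eta|_{K_n}$ depends only on the restrictions of $\eta\circ\delta$ to the groups $Q\cap g_iK_ng_i^{-1}$.

For fixed $\eta$ and large $n$, these restrictions are trivial. So $\pi_\eta$ and $i_Q\tau$ have the same expansion (\ref{e:LCE}).

Now fix $n$. Let $Z$ be the exponential of a small lattice in the Lie algebra of the split center of $L$. It is central in $L$. We may assume that it acts trivially on $\tau$ and lies in all the groups $g_iK_ng_i^{-1}$. The group $\delta(Z)$ is nontrivial, so we can choose $\eta$ nontrivial on it. Then $\pi_\eta^{K_n}=0$.

Let $\mathcal E$ be the set of orbits that have a nonzero coefficient for some composition factor of this $\pi_\eta$. A maximal element of $\mathcal E$ is a leading orbit of every factor in which it occurs. By Proposition \ref{p:mass}(3), its coefficient in $\pi_\eta$ is positive. Since $\CO$ is a leading orbit of $\pi_\eta$, it follows that $\CO$ is maximal in $\mathcal E$. Hence some composition factor of $\pi_\eta$ lies in $\Pi(\CO,N)$, and its level is greater than $n$.

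The last claim now follows from Theorem \ref{t:general}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:general}(2)]
Suppose $\kappa(\CO)>0$. By Theorem \ref{t:general}(1), the level is bounded on $\Pi(\CO,N)$, and it is bounded on $\Pi(\CO)$ if $\kappa(\CO)=\infty$. By Proposition \ref{p:twist}, no member of $\Pi(\CO)$ is of the form $i_Q\tau$ with $Q$ proper. Proposition \ref{p:induced} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Combine Theorem \ref{t:general} with Proposition \ref{p:kappa}. When $\kappa(\CO)=\infty$, part (1) follows from the bound on the level and Proposition \ref{p:mass}(3).
\end{proof}

\section{\bf Special orbits of split groups}\label{s:special}

In this section $\bfG$ is split and $G=\bfG(F)$. Let $d^\vee$ be the Spaltenstein duality map from nilpotent orbits of the dual Lie algebra $\fg^\vee$ to nilpotent orbits of $\fg_\bC$. Its image is the set of special orbits. The \emph{geometric wavefront set} of $\pi$ consists of the maximal geometric orbits that contain an orbit occurring in (\ref{e:LCE}).

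\begin{theorem}[{Ciubotaru--Mason-Brown--Okada \cite[\S1.2]{CMBO}}]\label{t:CMBO}
Let $\mathbf M$ be a split connected reductive $F$-group, with $p$ sufficiently large. Let $\tau$ be an irreducible Iwahori-spherical representation of $\mathbf M(F)$ with real infinitesimal character, and let $\bO^\vee$ be the nilpotent orbit in the Langlands parameter of its Aubert--Zelevinsky dual. Then the geometric wavefront set of $\tau$ is $\{d^\vee(\bO^\vee)\}$.
\end{theorem}

Every $\bO^\vee$ arises in this way. So every special orbit of $\mathbf M$ is the geometric wavefront set of an irreducible representation. We also need a fact about special orbits, which can be read off from their classification.

\begin{lemma}\label{l:special}
A special orbit $\bO\subset\fg_\bC$ which is not rigid is induced from a special orbit of a proper Levi subalgebra.
\end{lemma}

\begin{proof}
We may assume that $\fg_\bC$ is simple. In type $A$ all orbits are special.

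\smallskip
\noindent{\bf Types $B$, $C$, $D$.} Let $c_1\ge c_2\ge\dots$ be the column lengths of the partition of $\bO$, so that the part $i$ has multiplicity $c_i-c_{i+1}$. Call $i$ \emph{free} if it is odd in types $B$, $D$, or even in type $C$. The parts that are not free have even multiplicity. We use three facts from \cite[\S6.3, \S7.3]{CM}.
\begin{itemize}
\item The orbit is special if and only if each positive even number (type $B$), or each odd number (types $C$, $D$), occurs an even number of times among the $c_i$.
\item The orbit is rigid if and only if the nonzero $c_i$ are distinct and no free part has multiplicity $2$.
\item Induction from $\mathfrak{gl}(m)\times\fg'$, with the zero orbit on the first factor, adds two columns of length $m$ and then applies the collapse.
\end{itemize}
Very even partitions cause no difficulty, since their two orbits are exchanged by an automorphism.

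Suppose $c_i=c_{i+1}=m>0$. Deleting these two columns gives a special partition of the same type, and $\bO$ is induced from it.

Otherwise the nonzero $c_i$ are distinct. As $\bO$ is special, they are all odd in type $B$ and all even in types $C$, $D$. As $\bO$ is not rigid, $c_i=c_{i+1}+2$ for some free $i$. Delete the columns $c_i$ and $c_{i+1}$. The result is a partition of the same type, because $c_{i-1}-c_{i+2}$ is even when $i>1$. It is special, by the parity of its columns. Adding two columns of length $c_i-1$ gives the partition of $\bO$ with the two parts $(i,i)$ replaced by $(i+1,i-1)$. Its collapse is the partition of $\bO$.

\smallskip
\noindent{\bf Exceptional types.} Write $\bO=d^\vee(\bO^\vee)$. Suppose $\bO^\vee$ meets a proper Levi subalgebra $\fm^\vee$, and let $\bO^\vee_M$ be an orbit in the intersection. Then $\bO$ is induced from the special orbit $d^\vee(\bO_M^\vee)$, by \cite[Proposition A2]{BV}. Otherwise $\bO^\vee$ is distinguished. The duals of the distinguished orbits are listed in Table \ref{tab}, see \cite[\S13]{Ca} and the list of rigid orbits in \cite{dG}. Each is rigid, or else nonzero and even. A nonzero even orbit is induced from the zero orbit of a proper Levi subalgebra \cite[\S7.1]{CM}.
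\end{proof}

\begin{table}[h]
\begin{tabular}{|c|l|l|}
\hline
Type & Rigid & Nonzero and even\\
\hline\hline
$G_2$ & $0$ & $G_2(a_1)$\\
\hline
$F_4$ & $0,\ \widetilde A_1,\ A_1+\widetilde A_1$ & $F_4(a_3)$\\
\hline
$E_6$ & $0,\ A_1$ & $A_2$\\
\hline
$E_7$ & $0,\ A_1,\ 2A_1,\ A_2+2A_1$ & $A_2,\ D_4(a_1)$\\
\hline
$E_8$ & $0,\ A_1,\ 2A_1,\ A_2+A_1,$ & $A_2,\ 2A_2,\ D_4(a_1),$\\
 & $A_2+2A_1,\ D_4(a_1)+A_1$ & $D_4(a_1)+A_2,\ E_8(a_7)$\\
\hline
\end{tabular}
\medskip
\caption{Duals of the distinguished orbits in exceptional types}\label{tab}
\end{table}

\begin{proof}[Proof of Theorem \ref{t:converse}]
If $\bO$ is rigid, apply Theorem \ref{t:main}(2). Suppose it is not. By Lemma \ref{l:special}, it is induced from a special orbit $\bO_M$ of a proper Levi subgroup $\mathbf M$, which we may take to be standard. By Theorem \ref{t:CMBO}, there is an irreducible representation $\tau$ of $\mathbf M(F)$ with geometric wavefront set $\{\bO_M\}$. Geometric wavefront sets are compatible with induction \cite[II.1.3]{MW}, so that of $i_P\tau$ is $\{\bO\}$ for $P\in\mathcal P(M)$. Hence some rational orbit $\CO\subset\bO$ is a leading orbit of $i_P\tau$. By Proposition \ref{p:twist}, the set $\Pi(\CO,N)$ is infinite for $N=c_\CO(i_P\tau)$.
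\end{proof}

\end{document}
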